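# Abelian varieties over $\mathbf Q$ of small odd conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every non-zero abelian variety over $\mathbf Q$ of odd conductor less than $121$, or of prime conductor less than $277$, is an elliptic curve. Both bounds are sharp. The proof assumes no bound on the dimension, no property of $L$-series and no Riemann hypothesis.

## 1. Introduction

This article concerns the abelian varieties over $\mathbf Q$ of a given conductor, in all dimensions at once. Conductor $1$ does not occur, by Fontaine [Fo] and Abrashkin [Ab]. The closest earlier results are these:

- Schoof [Sc] classified the semi-stable abelian varieties with good reduction outside one prime $p\le13$. Some further small primes have been treated since; see [CG].
- Verhoek [Ve] replaced semi-stability by a bound on the level of ramification. He determined the abelian varieties of conductor $27$ and, under the generalized Riemann hypothesis (GRH), those of conductor $49$.
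- Assuming analytic continuation and a functional equation, Mestre [Me] showed that the conductor exceeds $10^g$ in dimension $g$. Assuming automorphy and a form of GRH, Booker and Sutherland [BS] listed the abelian surfaces of conductor at most $1500$ up to isogeny.
- Brumer and Kramer [BK2] excluded most odd conductors up to $500$ for semi-stable abelian *surfaces* with endomorphism ring $\mathbf Z$.

The method of Fontaine, Schoof and Verhoek bounds the degree of a whole division field. For conductor $p$, the available bound on the root discriminant of the $2$-division field is $4\sqrt p$. This is beyond the reach of Odlyzko's bounds when $p>31$, and even under GRH when $p>125$. We go further by using the conductor itself, and not only the level of ramification.

**Theorem 1.1.** *Let $A$ be a non-zero abelian variety over $\mathbf Q$ of odd conductor $N$.*

1. *If $N<121$, then $A$ is an elliptic curve.*
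2. *If $N<277$ is squarefree and $N\ne249$, then $A$ is isogenous to a product of elliptic curves.*
3. *If $N<277$ is a prime power and $N\ne121,169$, then $A$ is an elliptic curve.*

Every bound and exception is needed. The surfaces $J_0(11)^2$ and $J_1(13)$ have conductors $121$ and $169$, and there are surfaces with endomorphism ring $\mathbf Z$ of conductors $249$ and $277$ [BK2].

As in [Ve], call an abelian variety *modular* if it is isogenous to a product of varieties attached to newforms of weight $2$. Elliptic curves over $\mathbf Q$ are modular [BCDT], and the last two surfaces are not. We obtain:

**Theorem 1.2.** *The least odd conductor of an abelian variety over $\mathbf Q$ of dimension at least $2$ is $121$.*

**Theorem 1.3.** *The least odd squarefree conductor of a non-modular abelian variety over $\mathbf Q$ is $249$. The least prime conductor of one is $277$.*

Here conductor $2$ is excluded by [Sc]. Theorem 1.1 also removes GRH from Verhoek's result on conductor $49$. We do not prove Mestre's inequality in general, and we do not classify the varieties of conductor $121$ or $169$, or of even conductor.

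Section 2 gives discriminant bounds for subfields of $2$-division fields. Section 3 shows that the simple constituents of $A[2]$ have order $2$ or $4$. Section 4 bounds the number of constituents of order $2$. In Section 5 this gives dimension $1$ directly when $N$ is not squarefree. For squarefree $N$ it gives dimension at most $2$, and the theorem of Brumer and Kramer finishes the proof. The facts (T1)–(T3) that we quote from tables of number fields are stated in the Appendix.

Two ideas are taken from Brumer and Kramer. One is to combine McLaughlin's classification with discriminant bounds for non-Galois subfields [BK1]. The other is to charge to the conductor each failure to interchange adjacent constituents [BK2].

## 2. Group schemes and ramification

Throughout, $A$ is non-zero, of dimension $g$ and odd conductor $N$. Put $T=T_2(A)$ and $V=T\otimes\mathbf Q_2$. For each prime $p$ fix decomposition and inertia groups $D_p\supset I_p$ in $G_{\mathbf Q}$. Let $I_p^u$ be the ramification groups in Serre's upper numbering. As in [Ve], $A$ is *ramified of level $i$* at an odd prime $p$ if $I_p^u$ acts trivially on $V$ for all $u>i$.

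If a group $K$ acts on a module $W$, then $[W,K]$ is the span of the elements $(\sigma-1)w$.

### 2.1. Group schemes

A *layer* is a Galois subquotient $W$ of $A'[2]$, where $A'$ is isogenous to $A$. Schematic closure makes $W$ a finite flat group scheme over $\mathbf Z_2$. Its multiplicative and connected parts $W^m\subset W^0$ are $D_2$-stable. They pass to submodules by intersection and to quotients by projection.

The group $I_2$ acts trivially on $W^m$ and on $W/W^0$. The $I_2$-module $W^0/W^m$ has no trivial composition factor [Ra]. A layer of order $2$ is $\mathbf Z/2$ if $W^0=0$, and $\mu_2$ otherwise.

**Lemma 2.1.** *Let $W$ be a layer. Then $I_2^u$ acts trivially on $W$ for $u>1$, and $I_2$ acts trivially on $[W,I_2^1]$.*

*Proof.* The first statement is Fontaine's bound [Fo]. For the second, let $\mathrm{Fil}^jW$ be the Abbes–Saito ramification filtration of the group scheme $W$. The group $I_2^{j-1}$ acts trivially on $W/\mathrm{Fil}^jW$ [AS], so $[W,I_2^1]\subset\mathrm{Fil}^2W$. By [Ha1], $\mathrm{Fil}^jW=0$ for $j>2$. By [Ha2], inertia acts on the graded piece of index $j$ through the tame characters given by its action on $2^j$. For $j=2$ these are trivial. ∎

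The conductor $M$ of a layer $W$ is the odd integer defined by
$$v_p(M)=\operatorname{codim}W^{I_p}+\int_0^\infty\operatorname{codim}W^{I_p^u}\,du\qquad(p\text{ odd}).\tag{2.1}$$
The integral is the Swan conductor. It is an integer, it is additive in exact sequences, and it is the same for $A[2]$ and for $V$.

Following [BK2], a simple Galois constituent of $A[2]$ of dimension greater than $1$ is called *exceptional*. The product of the conductors of the exceptional constituents, with multiplicity, divides $N$.

### 2.2. Discriminants

Let $\Omega$ be a finite $G_{\mathbf Q}$-set, and let $d(\Omega)$ be the absolute discriminant of its étale algebra. For a group $K$ acting on $\Omega$, let $o(K)$ be the number of orbits, and put $\operatorname{ind}K=|\Omega|-o(K)$. Then $\operatorname{ind}\langle K,K'\rangle\le\operatorname{ind}K+\operatorname{ind}K'$, and
$$v_p(d(\Omega))=\operatorname{ind}I_p+\int_0^\infty\operatorname{ind}I_p^u\,du.\tag{2.2}$$
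Let $P$ be the wild inertia group at $2$. Its orbits have $2$-power size, and those inside one $I_2$-orbit have equal size.

**Lemma 2.2.** *Suppose that the action on $\Omega$ factors through the action on a layer, and put $r=|\Omega|$. Then $v_2(d(\Omega))$ is even, and*
$$v_2(d(\Omega))\le 2r-o(P)-o(I_2),$$
*with equality only if $o(I_2^1)=o(P)$. In particular $v_2(d(\Omega))\le2r-2$. It is at most $2r-4$ if $r$ is not a power of $2$, and at most $8$ if $r=7$.*

*Proof.* The inequality and the condition for equality follow from (2.2) and Lemma 2.1. The sign character has conductor exponent at most $2$ at the prime $2$. Hence the squarefree part of the discriminant is odd.

If $r$ is not a power of $2$, then either $o(P)=o(I_2)=2$ or $o(P)\ge3$. If $r=7$, then $o(P)\ge3$. Moreover $o(P)=3$ forces $o(I_2)=3$, and $o(P)=4$ forces $o(I_2)\ge2$. ∎

For a symplectic $\mathbf F_2$-space $E$, let $\Theta(E)$ be the set of quadratic forms of Arf invariant $1$ that induce the pairing. It has $6$ elements if $\dim E=4$, and this identifies $\mathrm{Sp}_4(\mathbf F_2)$ with $S_6$. It has $28$ elements if $\dim E=6$.

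**Lemma 2.3.** *Let $E$ be a layer of dimension $4$ or $6$ with an invariant symplectic form. Let $\Omega$ be $\Theta(E)$, or the complement of a fixed point in $\Theta(E)$. Then*
$$v_2(d(\Omega))\le 4,\ 6,\ 44,\ 48\qquad\text{for}\qquad|\Omega|=5,\ 6,\ 27,\ 28.$$

*Proof.* By Lemma 2.1, $Y=[E,I_2^1]$ lies in $E^{I_2^1}=Y^\perp$. Choose a Lagrangian $X\supset Y$. Then $I_2^1$ fixes $X$ pointwise, so it preserves the restriction to $X$ of each form in $\Theta(E)$. These restrictions are the non-zero linear forms on $X$. Each occurs twice if $\dim E=4$ and four times if $\dim E=6$. Hence $o(I_2^1)\ge3,3,7,7$ in the four cases.

By writing $|\Omega|$ as a sum of powers of $2$ one finds $o(P)+o(I_2)\ge4,4,8,6$. Equality requires $o(P)\le2,3,6,4$. Lemma 2.2 gives the bounds $6,8,46,50$, and by parity it suffices to show that they are not attained.

Comparing $o(P)$ with $o(I_2^1)$ leaves one possibility: $|\Omega|=6$, the $P$-orbits are the three pairs above, and $I_2$ permutes them transitively. The two forms in a pair differ by $\langle x,\cdot\rangle$, and the three pairs give the three non-zero $x\in X$. So $I_2$ permutes these vectors transitively. But it fixes $Y\ne0$, a contradiction. ∎

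## 3. Simple group schemes

In Sections 3 and 4 we assume:

> **(S)** $N<121$; or $N<277$ is squarefree; or $N=243$ and $A$ is not ramified of level $\frac12$ at $3$.

**Proposition 3.1.** *Every exceptional constituent of $A[2]$ has dimension $2$.*

Fix an exceptional constituent $E$, of conductor $M$, and put $G=\operatorname{Gal}(\mathbf Q(E)/\mathbf Q)$. Since $E$ is faithful and simple, $G$ has no non-trivial normal $2$-subgroup.

### 3.1. Inertia at odd primes

**Lemma 3.2.** *It is impossible that $E$ is unramified outside $\{2,p\}$, where either $p=3$ and the ramification at $3$ is tame, or $p\in\{5,7\}$ and inertia at $p$ has order at most $2$.*

*Proof.* The root discriminant of $\mathbf Q(E)$ would be less than $12$, so $|G|\le35$ by (T1). By the Kronecker–Weber theorem, the maximal abelian subfield lies in $\mathbf Q(i,\sqrt p)$.

The Fitting subgroup $F$ of $G$ is non-trivial of odd order. Hence $F\ne G$, so $|F|\le17$ and $F$ is abelian. The group $G/F$ embeds in $\operatorname{Aut}F$ and has order at most $35/|F|$. It is therefore cyclic, and so it has order $2$.

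Thus $\mathbf Q(E)$ is an abelian extension of odd degree of $k=\mathbf Q(i)$ or $k=\mathbf Q(\sqrt{\pm p})$. It is tame, and unramified outside $6$. These fields have class number $1$ or $2$. The multiplicative groups of their residue fields above $6$ are $2$-groups, except above $2$ in $\mathbf Q(\sqrt{-3})$ and $\mathbf Q(\sqrt5)$. There they are generated by global units. Class field theory gives $F=1$, a contradiction. ∎

Wild ramification at an odd prime forces a conductor exponent of at least $3$. So Lemma 3.2 gives $M\ge11$, and (S) gives $M^2\nmid N$. The semisimplification of $A[2]$ is self-dual. Hence $E$ occurs once and is self-dual.

If $b$ is a non-zero invariant bilinear form on $E$, then $b$ or $b+b^t$ is non-zero and symmetric. The diagonal of a symmetric invariant form is an invariant linear form, so it vanishes. Thus $G\subset\mathrm{Sp}(E)$.

Call $\dim[E,\sigma]$ the *rank* of $\sigma$. Elements of rank $1$ are transvections. If $\sigma$ has rank $2$, there are two cases. If $[E,\sigma]$ is isotropic, then $\sigma$ is an involution. Otherwise $U=[E,\sigma]$ is non-degenerate and $\sigma$ has order $3$; we then call $\sigma$ a *rotation*. It lies in $\mathrm{Sp}(U)\cong S_3$, which is generated by two transvections.

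**Lemma 3.3.** *Let $p\mid M$, and let $K$ be the image of $I_p$ in $G$.*

1. *If $v_p(M)=1$, then $K$ is generated by a transvection.*
2. *If $v_p(M)=2$, then $K$ is generated by a rotation or by an involution of rank $2$. The latter requires $M=p^2q\in\{45,63,75,99,117\}$.*
3. *Otherwise $M\in\{27,81,243\}$, and wild inertia is generated by a rotation $\tau$. With $U=[E,\tau]$ and $s$ the upper ramification break, the possibilities are:*

| $M$ | $s$ | $K$ |
|---|---|---|
| $27$ | $1/2$ | $\mathrm{Sp}(U)$ |
| $81$ | $1$ | $\langle\tau\rangle$ |
| $81$ | $1/2$ | $S_3$, acting on $U^\perp$ through a transvection |
| $243$ | $3/2$ | $\mathrm{Sp}(U)$ |
| $243$ | $1$ | generated by $\tau$ and a transvection of $U^\perp$ |

*Proof.* In (1) and (2) the ramification is tame, so $K$ is cyclic. Lemma 3.2 excludes involutions when $M=25$ or $49$.

In (3) the ramification is wild, by Lemma 3.2. The invariants of a $3$-group have even codimension. Codimension at least $4$ would force $M=243$ and Swan conductor $1$. But for $M=243$, (S) makes the Swan conductor greater than $1$. So wild inertia is generated by a rotation.

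The plane $U$ contributes $2+2s$ to $v_3(M)$. By the Hasse–Arf theorem, $s$ is an integer if $K$ acts on $U$ through $\langle\tau\rangle$. It is half an odd integer if $K$ acts through $S_3$. The action on $U^\perp$ is tame and accounts for the rest of the exponent. This gives the table. ∎

**Lemma 3.4.** *If $M\in\{25,49,81\}$, then $E$ is the orthogonal sum of the planes of a conjugacy class of rotations in $G$. Each plane is stable under $I_p$, where $p\mid M$.*

*Proof.* Inertia contains a rotation $\tau$. By (2.2) and Lemma 3.3, the root discriminant of $\mathbf Q(E)$ is less than $4\cdot3^{4/3}<17.32$. So $|G|<140$ by (T1).

Suppose that $G$ is not solvable. Then $G$ is $A_5$ or $S_5$. Only one of their simple modules admits a rotation, the $4$-dimensional summand of $\mathbf F_2^5$. Lemma 2.3 then gives a quintic field of absolute discriminant at most $16\cdot81$, contrary to (T2).

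So $G$ is solvable. Let $F$ be its Fitting subgroup, which has odd order. *Two rotations that generate a group of odd order commute.* Indeed, that group acts faithfully on the sum of their planes, which is non-degenerate of dimension at most $4$, and subgroups of $S_6$ of odd order are abelian.

Hence the $F$-conjugates of $\tau$ generate a $3$-group normalized by $F$. So $\tau$ centralizes the part $F'$ of $F$ of order prime to $3$. Then $F'$ stabilizes the plane $[E,\tau]$ and acts trivially on it. As $E^{F'}$ is a submodule, $F'=1$. Thus $F$ is the largest normal $3$-subgroup of $G$.

Suppose that $3$ divides $|G/F|$. Since $G/F$ has no non-trivial normal $3$-subgroup, $|G/F|\ge12$. Then $|F|\le9$ and $G/F$ embeds in $\operatorname{Aut}F$. This forces $G/F\supset\mathrm{SL}_2(\mathbf F_3)$ and $|G|\ge216$, which is impossible.

So $\tau\in F$, and all conjugates of $\tau$ commute. The planes of commuting rotations are equal or orthogonal, which gives the decomposition. Finally, $I_p$ stabilizes $[E,\tau]$ and acts with rank at most $1$ on its orthogonal complement. So it moves no plane. ∎

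### 3.2. Proof of Proposition 3.1

If $M\notin\{25,49,81\}$, then $G$ contains a transvection, by Lemma 3.3. Let $H$ be the normal subgroup generated by all transvections in $G$. By Clifford's theorem, $E=E_1\oplus\dots\oplus E_k$ with simple non-trivial $H$-modules $E_i$.

A transvection acts non-trivially on exactly one summand. Hence the $E_i$ are pairwise non-isomorphic and orthogonal, $G$ permutes them transitively, and $H=\prod H_i$ with $H_i\subset\mathrm{Sp}(E_i)$.

Put $e=\dim E_i$. By McLaughlin's classification [Mc], an irreducible subgroup of $\mathrm{Sp}_e(\mathbf F_2)$ generated by transvections is one of the following:

- $S_m$ on the non-trivial constituent of $\mathbf F_2^m$, where $m\in\{e+1,e+2\}$ and $m\ne4$;
- $\mathrm{Sp}_e(\mathbf F_2)$ or $\mathrm O_e^\pm(\mathbf F_2)$, where $e\ge6$.

We estimate the odd part of $d(\Omega)$ as follows. If transvections have index $\lambda$ on the set $\Omega$ under consideration, then a rotation and its group $\mathrm{Sp}(U)$ have index at most $2\lambda$. By Lemma 3.3, (2.1) and (2.2),
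$$v_p(d(\Omega))\le\lambda\,v_p(M),\tag{3.1}$$
except possibly when inertia at $p$ is generated by an involution of rank $2$.

**Case 1: symmetric groups.** Here $H_i=S_m$ is its own normalizer in $\mathrm{Sp}(E_i)$. So $G\subset S_m\wr S_k$ acts transitively on a set $\Omega$ of $r=km$ letters. Transvections are transpositions and rotations are $3$-cycles. We include here the situation of Lemma 3.4, with $m=3$ and $\Omega$ the set of non-zero vectors in the planes. In that situation the odd part of $d(\Omega)$ is $M$.

A product of $j$ disjoint transpositions in $S_m$ has rank $j$ if $2j<m$, and rank at least $j-2$ otherwise. An involution of rank $2$ that moves a summand swaps two planes and has index $3$. So an involution of rank $2$ has index at most $3$, or at most $4$ if $m=8$.

Therefore, if $m\ne8$, the odd part of $d(\Omega)$ divides $M$ or $p^3q$, and it is at most $375$. If $m=8$, it is at most $1875$. By Lemma 2.2 the root discriminant is at most
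$$4\,(375/16)^{1/9}<5.7\quad(9\le r\le15),\qquad 4\,(1875/4)^{1/16}<5.9\quad(r\ge16).$$
Both contradict (T1). The remaining values of $r$ are these.

- If $r=3$, then $\dim E=2$, as claimed.
- If $r=5$, the odd part of $d(\Omega)$ is at most $275$. Lemma 2.3 gives $d(\Omega)\le4400$. This contradicts (T2).
- If $r=6$, then $\dim E=4$ and $\Omega\cong\Theta(E)$. Lemma 2.3 gives $d(\Omega)\le64\cdot375=24000$. By (T2), an odd part at most $375$ must be $13^2$ or $353$. Neither divides $M$ or $p^3q$.
- If $r=7$, Lemma 2.2 gives $d(\Omega)\le2^8\cdot275<5^7$, contrary to (T1).
- If $r=8$, then $\dim E=6$ and $G=S_8$. This is covered by Case 2.

**Case 2: $\dim E=6$ and $G$ is $S_8$, $\mathrm O_6^-(\mathbf F_2)$ or $\mathrm{Sp}_6(\mathbf F_2)$.** The first and last groups are transitive on $\Theta(E)$. The second has orbits of sizes $1$ and $27$.

A transvection has index $6$ on $\Theta(E)$, and any involution has index at most $14$. So the odd part of the discriminant is at most $M^6$, or at most $M^6p^2$ when $M=p^2q$. In both cases it is at most $275^6$. By Lemma 2.3 there is a field of degree $28$ or $27$ with root discriminant at most
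$$(2^{48}\,275^6)^{1/28}<10.94\qquad\text{or}\qquad(2^{44}\,275^6)^{1/27}<10.79.$$
Both contradict (T1).

**Case 3: the other symplectic and orthogonal groups.** Now $e\ge8$, or $e=6$ and $k\ge2$. Let $\Omega$ be the union of the sets $E_i\setminus\{0\}$. A transvection has index $2^{e-2}$ on $\Omega$, and an involution of rank $2$ has index at most $2^{e-1}$. So (3.1) holds for all odd $p$. Some orbit therefore gives a field of root discriminant less than
$$4\cdot275^{\,2^{e-2}/(k(2^e-1))}.$$
If $k=1$, this is less than $16.4$, and every orbit has at least $119$ elements. If $k\ge2$, it is less than $8.2$, and every orbit has at least $27$ elements. Both contradict (T1). ∎

### 3.3. Cubic fields

An exceptional constituent $E$ now corresponds to a cubic field $k_E$.

**Proposition 3.5.** *The discriminant of $k_E$ is $\pm M$ or $\pm4M$, and $2$ is not inert in $k_E$. There is at most one exceptional constituent, except possibly when $N=209$ and there are two, with discriminants $-44$ and $-76$.*

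*Proof.* The permutation module of $k_E$ is $E\oplus\mathbf F_2$, so the odd part of the discriminant is $M$. Lemma 2.2 gives the $2$-part.

If there is more than one exceptional constituent, then $N$ is squarefree and their conductors are at most $25$. By (T3), the discriminants are then $\{-44,-76\}$ or $\{-44,-23\}$. So in every case $2$ is inert in at most one of the fields.

The $D_2$-modules $A[2]^m$ and $A[2]/A[2]^0$ have dual semisimplifications. Hence the simple unramified $D_2$-module of dimension $2$ occurs in $A[2]$ an even number of times. It occurs in $E$ exactly when $2$ is inert in $k_E$. So this never happens, and $-23$ is excluded. ∎

## 4. Extensions of simple group schemes

Replace $A$ by a member of its isogeny class of least Faltings height, and put $W=A[2]$. Dividing by a subgroup $\mu_2$ lowers the height by $\frac12\log2$, and dual varieties have equal height [Fa]. Therefore
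$$W\text{ has no submodule }\mu_2\text{ and no quotient }\mathbf Z/2.\tag{4.1}$$
The Cartier dual $A^\vee[2]$ also satisfies (4.1).

We use the following notation:

- $2a$ is the number of constituents of order $2$;
- $n$ is $N$ divided by the product of the conductors of the exceptional constituents;
- $c(E)$ is the $2$-rank of the narrow class group of $k_E$, and $c=\sum_Ec(E)$.

### 4.1. Splitting extensions

Say that a layer $0\to\mathbf Z/2\to B\to Y\to0$ *splits* if $\mathbf Z/2$ has a Galois-stable complement $Y'$ with $B/Y'$ étale. If $Y=E$ is exceptional, the underlying extension of Galois modules has a class $\xi\in H^1(G_{\mathbf Q},E)$.

**Lemma 4.1.** *Let $B$ be such an extension.*

1. *Let $Y=\mu_2$. If $B$ is unramified at all odd primes, except possibly one prime $p\equiv\pm3\pmod8$, then $B$ splits.*
2. *Let $Y=E$. Then $\xi$ vanishes on $I_2$. For $p$ odd, it vanishes on $I_p$ if $[B,I_p]\cap\mathbf Z/2=0$, or if $D_p$ acts irreducibly on $E$.*
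3. *The classes in $H^1(G_{\mathbf Q},E)$ that vanish on every $I_p$ form a space of dimension at most $c(E)$.*
4. *If $Y=E$ is ramified at $2$ and $\xi=0$, then $B$ splits.*

*Proof.* (1) The subgroup $B^0$ is a $D_2$-stable complement. So the quadratic character describing $B$ is trivial on $D_2$ and unramified outside $p$. Since $2$ is inert in the quadratic field of conductor $p$, the character is trivial. Take $Y'=B^0$.

(2) Let $K$ be the kernel of the action of $I_p$ on $E$. We have $H^1(S,E)=0$ for every subgroup $S\subset S_3$. So it suffices to show that $K$ acts trivially on $B$.

This is clear if $[B,I_p]\cap\mathbf Z/2=0$. That condition holds for $p=2$, since $[B,I_2]\subset B^0$. For $p$ odd, $K$ acts through a cyclic $D_p$-stable subgroup of $\operatorname{Hom}(E,\mathbf F_2)$. This subgroup is trivial if $D_p$ acts irreducibly.

(3) The module $E$ is a direct summand of the permutation module of $k_E$. By Shapiro's lemma, these classes embed in the group of quadratic characters of $k_E$ that are unramified at all finite primes.

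(4) If inertia at $2$ acts on $E$ through a group of order divisible by $3$, then $E^m=0$ and $[E,I_2]=E^0=E$. If the order is $2$, then $E^m=E^0=[E,I_2]$ is a line. So $[E,I_2]=E^0$ in both cases.

Let $Y'$ be a Galois-stable complement. The group $B^0$ maps isomorphically onto $E^0$, and so does its subgroup $[Y',I_2]$. Hence $B^0\subset Y'$. ∎

Let $0=W_0\subset W_1\subset\cdots$ be a composition series of $W$. For $p$ odd, put $\Delta_p=[W,I_p]$. Say that $p$ *marks* the step $W_j/W_{j-1}$ if $\Delta_p\cap W_j\ne\Delta_p\cap W_{j-1}$.

Two consequences of this definition will be used for a layer $B=W_l/W_{j-1}$. If $I_p$ acts non-trivially on $B$, then $p$ marks one of its steps. If $p$ does not mark its first step, then $[B,I_p]$ meets that step trivially.

**Lemma 4.2.** *An odd prime $p$ marks at most $v_p(n)$ steps of order $2$.*

*Proof.* By self-duality, $\dim\Delta_p\le\dim[V,I_p]=\operatorname{codim}V^{I_p}$. An exceptional step $E$ accounts for at least $\dim[E,I_p]=\operatorname{codim}E^{I_p}$ dimensions of $\Delta_p$. Now subtract, using the additivity of the Swan conductor. ∎

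### 4.2. Constituents of order 2

Call a prime $p$ *harmless* if $p\equiv\pm3\pmod8$ and $D_p$ acts irreducibly on every exceptional constituent.

**Proposition 4.3.** *Suppose that every exceptional constituent is ramified at $2$. Let $p$ and $q$ denote distinct primes, with $p$ harmless.*

1. *If $c=0$ and $n$ is $1$ or a power of $p$, then $a=0$.*
2. *If $n=1$ and there is exactly one exceptional constituent, then $a\le c$.*
3. *If $c=0$ and $n=q$ or $n=pq$, then $a\le1$.*
4. *If there is no exceptional constituent, $n=p^2q$ and $q$ is harmless too, then $a\le1$.*

*Proof.* We have $\dim W^m=\dim W/W^0$. The same holds for each exceptional step, by the proof of Lemma 4.1(4). So every composition series has $a$ steps $\mathbf Z/2$ and $a$ steps $\mu_2$.

Choose a series that maximizes the sum of the positions of the steps $\mathbf Z/2$ minus the sum of the positions of the steps $\mu_2$. The dual series of $A^\vee[2]$ is then maximal too.

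A *run* is a layer formed by a maximal sequence of consecutive steps $\mathbf Z/2$. By (4.1), each run is followed by another step. By maximality, the extension of that step by the last step of the run does not split. This remains true if we change the composition series inside the run.

(1) No prime other than $p$ marks the last step of a run. So the extension splits by Lemma 4.1, and there is no run.

(2) By Lemma 4.1(1), every run is followed by the exceptional step. So there is at most one run $Z$, and it has dimension $a$. It is unramified everywhere, so its Galois action is trivial. By Lemma 4.1(2) and (4), each non-zero linear form on $Z$ gives a non-zero class vanishing on all inertia groups. Lemma 4.1(3) gives $a\le c$.

(3) Suppose that $a\ge2$. By Lemma 4.1, $q$ marks the last step of each run. By Lemma 4.2 there is only one run $Z$, of dimension $a$, and $q$ marks none of its other steps. The subgroup $[Z,I_q]$ lies below the last step, so it is zero. Thus $Z$ is unramified outside $p$.

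If the action on $Z$ were trivial, we could choose a series of $Z$ beginning with the line cut out by $\Delta_q$. Then $q$ would not mark the last step, a contradiction. So $p\mid n$ and $I_p$ acts non-trivially on $Z$. Hence $p$ marks a step of $Z$ other than the last.

Apply the same argument to $A^\vee[2]$. It shows that the steps $\mu_2$ of $W$ are consecutive and that $I_p$ acts non-trivially on their layer. So $p$ also marks a step $\mu_2$. This gives $v_p(n)\ge2$, a contradiction.

(4) Suppose that $a\ge2$. The argument for (3) gives the same two steps marked by $p$. Since $q$ is harmless, $p$ must also mark the last step of $Z$. This gives $v_p(n)\ge3$, a contradiction. ∎

Lemma 4.1(4) can fail when $E$ is unramified at $2$. That case needs a different count.

**Proposition 4.4.** *Suppose that $E$ is the only exceptional constituent and that $2$ does not split completely in $k_E$. Suppose that $n=1$, or that $n=3$ and $E$ is unramified at $3$. Then $a\le c+v_3(n)$.*

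*Proof.* Put $t=v_3(n)$. For a layer $B$, put $\rho(B)=\dim[B,I_3]$ if $n=3$, and $\rho(B)=0$ if $n=1$. Then $\rho(W)\le t$.

Let $W'$ be the smallest submodule of $W$ having $E$ as a constituent, and let $W''$ be the largest one not having it. Put
$$R=W'\cap W'',\qquad Y=W''/R,\qquad S=W/(W'+W'').$$
Then $W'/R\cong E$ and $2a=\dim R+\dim Y+\dim S$.

A subquotient of $W$ not involving $E$ is unramified at the odd primes not dividing $n$. By Lemma 4.1(1), its steps $\mu_2$ can be moved below its steps $\mathbf Z/2$. So (4.1) shows that $W''$ is étale and $W/W'$ is connected.

Let $R_0=[W',I_3]\subset R$ if $n=3$, and $R_0=0$ if $n=1$. The largest $2$-extension of $\mathbf Q$ unramified at the finite primes other than $3$ is $\mathbf Q(\sqrt{-3})$. So $R_0$ is Galois stable, and the action on $R/R_0$ is trivial.

Each non-zero linear form on $R/R_0$ gives an extension of $E$ by $\mathbf Z/2$. Its class is non-zero, by the minimality of $W'$. It vanishes on all inertia groups, by Lemmas 4.1(2) and 4.2. Applying this also to the dual of $W$, we get
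$$\dim R\le c+\rho(W'),\qquad\dim S\le c+\rho(W/W'').$$

Now consider $B=(W'+W'')/R=E\oplus Y$. The submodule $Y$ is étale, so $B^0$ injects into $E$. The quotient $B/E\subset W/W'$ is connected, so $B^0$ surjects onto it. Hence $Y$ is a subquotient of the $D_2$-module $E$.

If $\dim Y=2$, then $D_2$ acts non-trivially on $Y$. So $Y$ is ramified somewhere, which forces $n=3$ and $\rho(Y)=1$. Thus $\dim Y\le1+\rho(Y)$ in all cases.

Since $Y$ embeds in $W/W'$, we have $\rho(W')+\rho(Y)\le t$. Adding the three estimates gives $2a\le2c+2t+1$. ∎

The next bound is due to Brumer and Kramer [BK2] when $A$ is semi-stable and all its bad primes are $3$ modulo $4$.

**Proposition 4.5.** *If there is no exceptional constituent, then*
$$2g\le\sum_{p\equiv3\ (4)}v_p(N)+2\sum_{p\equiv1\ (4)}v_p(N).$$

*Proof.* For each $p\mid N$ we choose an element $\gamma_p\in G_{\mathbf Q}$ with $\gamma_p(i)=-i$, and a $\gamma_p$-stable subspace $Y_p\supset[V,I_p]$.

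- If $p\equiv3\pmod4$, let $\gamma_p\in D_p$ be a Frobenius element, and put $Y_p=[V,I_p]$.
- If $p\equiv1\pmod4$, let $\gamma_p$ be a complex conjugation, and put $Y_p=[V,I_p]+\gamma_p[V,I_p]$.

It suffices to prove that $Y=\sum Y_p$ equals $V$.

Let $L_0$ be the Galois submodule of $T$ generated by the groups $Y_p\cap T$, and put $L_{j+1}=2L_j+[L_j,G_{\mathbf Q}]$. We claim that
$$L_j=\sum_p(Y_p\cap L_j)+L_{j+1}\qquad(j\ge0).\tag{4.2}$$
This is clear for $j=0$. Assume it for $j$. Then $L_{j+1}/L_{j+2}$ is spanned by the elements $2y$ and $(\sigma-1)y$, with $y$ in some $Y_p\cap L_j$.

Fix such a $y$. The map $\sigma\mapsto(\sigma-1)y$ is a homomorphism to $L_{j+1}/(L_{j+2}+2L_j)$. It factors through the action on the layer $L_j/2L_j$. By Lemma 2.1, it therefore factors through the Galois group of $\mathbf Q(i,\sqrt q:q\mid N)$. That group is generated by $\gamma_p$ and the groups $I_q$.

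Now $2y$ and $(\gamma_p-1)y$ lie in $Y_p\cap L_{j+1}$. For $\sigma\in I_q$, the element $(\sigma-1)y$ lies in $Y_q\cap L_{j+1}$. This proves (4.2) for $j+1$.

All constituents are trivial, so the $L_j$ tend to $0$. By (4.2), $L_0\subset Y$. Hence $Y$ is Galois stable, and $V/Y$ is unramified at all odd primes.

The image of $T$ in $V/Y$, reduced modulo $2$, is a quotient of $W$. By Lemma 4.1(1) and (4.1), it has no step $\mathbf Z/2$. So it is multiplicative, and $I_2$ acts on $V/Y$ by the cyclotomic character. Then $(V/Y)(-1)$ is unramified at every prime, hence trivial. Frobenius eigenvalues at a good odd prime $\ell$ have absolute value $\sqrt\ell$ on $V$. So $V/Y=0$. ∎

## 5. Proof of Theorem 1.1

We use three earlier theorems.

- **(A)** [BK2, Proposition 1.7 of the arXiv version]. If a semi-stable abelian surface over $\mathbf Q$ with endomorphism ring $\mathbf Z$ has odd non-square conductor $N\le500$, then $N\in\{249,277,295,349,353,389,415,417,427,461\}$.
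- **(B)** [Sc, Theorem 1.3]. No non-zero abelian variety over $\mathbf Q$ has good reduction outside $5$ and is tamely ramified at $5$.
- **(C)** [Ve, Theorem 1.3]. An abelian variety over $\mathbf Q$ with good reduction outside $3$, ramified of level $\frac12$ at $3$, is isogenous to a power of $J_0(27)$. This part of Verhoek's theorem is unconditional.

Suppose first that $A$ is simple and satisfies (S).

### 5.1. Squarefree conductor

We show that $g\le2$.

If there is no exceptional constituent, we apply Proposition 4.5. The number $N$ has at most three prime factors, and if it has three then one of them is $3$. So $2g\le5$.

If there are two exceptional constituents, Proposition 3.5 shows that $N=209$ and that both are ramified at $2$. Here $n=1$, and $c=0$ by (T3). Proposition 4.3(1) gives $a=0$, so $g=2$.

Otherwise there is exactly one, $E$, of conductor $M$, and $g=a+1$. By (T3), $c\le1$. If $n>1$, then $M<121$ and $c=0$. There are four cases.

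- If $E$ is unramified at $2$, then $M\ge59$ by Proposition 3.5 and (T3). So $n$ is $1$ or $3$. By (T3), Proposition 4.4 applies and gives $a\le1$.
- If $E$ is ramified at $2$ and $n=1$, Proposition 4.3(2) gives $a\le1$.
- If $E$ is ramified at $2$ and $n$ is prime, Proposition 4.3(3) gives $a\le1$.
- If $E$ is ramified at $2$ and $n$ is composite, then $n\ge15$. So $M=11$ and $n$ is $15$ or $21$. The field $k_E$ is defined by $x^3-x^2+x+1$, which is irreducible modulo $3$. Thus $3$ is harmless, and Proposition 4.3(3) gives $a\le1$.

Hence $g\le2$. Since $N$ is squarefree, $A$ is semi-stable, with toric rank $1$ at each bad prime. The division algebra $\operatorname{End}(A)\otimes\mathbf Q$ acts on the character space of such a torus, so $\operatorname{End}(A)=\mathbf Z$. By (A), $g=2$ forces $N=249$.

### 5.2. The other conductors

Now $N\in\{9,25,27,45,49,63,75,81,99,117,243\}$. We show that $g=1$.

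Suppose that there is no exceptional constituent, so that $g=a$ and $n=N$.

- For $N=9,25,27,81,243$, Proposition 4.3(1) gives $g=0$, which is impossible.
- For $N=45,75,99,117$, Proposition 4.3(4) gives $g=1$.
- For $N=49,63$, Proposition 4.5 gives $2g\le3$.

Otherwise there is exactly one exceptional constituent $E$, and $g=a+1$. By Proposition 3.5 and (T3), $c=0$, and either $M=N$ or
$$(N,M)\in\{(81,27),\ (243,27),\ (243,81),\ (99,11)\}.$$
In these four cases $n$ is a power of $3$, and $3$ is harmless. Indeed $I_3$ contains a rotation in the first three, and the last was checked in §5.1.

If $E$ is ramified at $2$, Proposition 4.3(1) gives $a=0$. If it is not, Proposition 3.5 and (T3) leave only $M=N=243$, and Proposition 4.4 gives $a=0$.

### 5.3. Conclusion

Conductors are multiplicative and invariant under isogeny. Applying §5.1 to the simple factors of $A$ proves part (2).

If $N<121$, then §§5.1–5.2 show that every simple factor is an elliptic curve. Each has conductor at least $11$, so there is only one. This proves part (1).

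For part (3), a variety of prime conductor is simple, so §5.1 applies. By part (1), only $N=125$ and $N=243$ remain.

The invariants of a non-trivial $5$-group acting on $A[2]$ have codimension at least $4$. So a variety of conductor $125$ is tamely ramified at $5$, and (B) shows that there is none.

Let $N=243$. Then $A$ is simple, because a proper factor would have conductor at least $27$ by part (1). Since $243$ is not a power of $27$, (C) shows that $A$ satisfies (S). By §5.2, $A$ is an elliptic curve. ∎

## 6. Appendix

We quote the following unconditional facts.

**(T1)** By the Odlyzko–Poitou bounds [Po], [Di], a number field of degree at least $r$ has root discriminant greater than $b$, where:

| $r$ | $7$ | $9$ | $27$ | $36$ | $119$ | $140$ |
|---|---|---|---|---|---|---|
| $b$ | $5$ | $6$ | $11$ | $12$ | $16.5$ | $17.32$ |

The other facts come from the complete tables of number fields of small discriminant $d$. See [JR] and the sources listed there.

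**(T2)** A quintic field has $|d|\ge1609$, and $d$ is odd if $|d|<4432$. A sextic field has $|d|\ge9747$. The even values of $|d|\le24000$ for sextic fields are
$$2^6\cdot13^2,\qquad2^4\cdot3^3\cdot7^2,\qquad2^4\cdot11^3,\qquad2^6\cdot353.$$

**(T3)** The cubic fields with $|d|\le156$ have discriminants $49$, $81$, $148$ and
$$-23,-31,-44,-59,-76,-83,-87,-104,-107,-108,-116,-135,-139,-140,-152.$$
The prime $2$ is inert when $d=-23,-31,49,81$. It splits completely in no cubic field with $|d|<277$.

The narrow class group of a cubic field with $|d|\le1100$ has $2$-rank at most $1$. Its order is odd if $|d|=972$, and also if $|d|<491$ and $d\ne229,257,-283,-331$.
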